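# The computational threshold of the random-field Ising model, up to an additive constant in the degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Ising model at inverse temperature $\beta$ on an arbitrary graph of maximum degree $\Delta$, with independent $\mathcal N(0,H)$ external fields. We give an FPTAS and an exact sampler whenever $H\ge\frac2\pi\beta^2(\Delta-1)^2$. Earlier results required $H$ of order $\beta^2\Delta^4$ or more. The bound is optimal, including the constant: for $\beta<0$ and large $\Delta$, counting and sampling are intractable when $H\le\frac2\pi\beta^2(\Delta-5)^2$, unless $\mathsf{NP}=\mathsf{RP}$.

## 1. Introduction

The Ising measure on an $n$-vertex graph $G=(V,E)$ is
$$\mu(\sigma)=\frac1Z\exp\Big(\beta\sum_{uv\in E}\sigma_u\sigma_v+\sum_{v\in V}h_v\sigma_v\Big),\qquad \sigma\in\{\pm1\}^V .$$
In the random-field model, the graph is fixed first and the fields $h_v$ are then drawn independently. Throughout, $\beta\ne0$ is fixed, $b=|\beta|$ and $\theta=\tanh b$.

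### Previous results

Helmuth, Lee, Perkins, Ravichandran and Wu [1] gave an FPTAS and an approximate sampler that work with high probability over $\mathcal N(0,H)$ fields on every graph of maximum degree $\Delta$. For $\beta$ bounded away from zero they require $H=\Omega(\beta^2\Delta^6)$. A remark in [1] brings the exponent arbitrarily close to $4$.

For $\beta>0$, Han [2] proved polynomial mixing of Glauber dynamics. His condition requires
$$\mathbb P(|h_v|\le b\Delta)<\frac1{2(\Delta-1)},\tag{1}$$
and hence $H=\Omega(\beta^2\Delta^4)$. Both proofs need the vertices whose field can be overruled by their neighbours not to percolate. Weaker fields have been treated under spatial mixing assumptions on $\mathbb Z^d$ [3] and on graphs of stretched-exponential growth [2].

For arbitrary fields there is an FPTAS when $(\Delta-1)\theta<1$ [4, 5]. For $\beta<0$ and $h=0$, the problem is hard when $(\Delta-1)\theta>1$ [6, 7]. I know of no earlier hardness result for random fields.

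### New results

Let $L$ have the logistic density $\frac12\operatorname{sech}^2x$, and put
$$f(x)=\frac12\log\frac{\cosh(x+b)}{\cosh(x-b)}=\operatorname{artanh}(\theta\tanh x).$$
Then
$$f'(x)=\tfrac12\big(\tanh(x+b)-\tanh(x-b)\big)=\mathbb P(|x+L|\le b).$$
Thus $f$ is odd, $|f|\le b$, $0<f'\le\theta$, and $f'$ is even and unimodal with integral $2b$. The governing parameter is
$$\kappa=\sup_{v\in V,\ a\in\mathbb R}\mathbb E f'(h_v+a).$$
A convolution of even unimodal functions is even and unimodal. So for $\mathcal N(0,H)$ fields the supremum is at $a=0$, it is nonincreasing in $H$, and
$$\kappa=\mathbb P(|h_v+L|\le b)<b\sqrt{2/(\pi H)}.\tag{2}$$

**Theorem 1.** Fix $d\ge1$. Let the fields be independent, with $d\kappa<1$. Suppose that for every $r\ge0$, the graph $G$ has at most $Ad^r$ self-avoiding walks with $r$ edges. For each $\delta\in(0,1)$, with probability at least $1-\delta$ over $h$, the following hold for all $\varepsilon\in(0,1)$.

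(a) A deterministic algorithm finds an interval of length at most $\varepsilon$ containing $\log Z$, in time $\operatorname{poly}(A/(\varepsilon\delta))$.

(b) An exact sampler for $\mu$ halts in time $\operatorname{poly}(A/(\varepsilon\delta))$ with probability at least $1-\varepsilon$.

The polynomials depend only on $b,d,\kappa$. Both algorithms are correct for every $h$; only their running times depend on $h$. In addition:

(c) If $G$ has maximum degree $\Delta\ge2$ and $(\Delta-1)^2\kappa<1$, the sampler's expected running time, averaged over $h$, is $O(n)$.

For maximum degree $\Delta\ge2$, take $d=\Delta-1$ and $A=2n$. The condition for (a) and (b) becomes
$$(\Delta-1)\kappa<1 .$$
Running times count arithmetic operations on real numbers, including $\exp$, $\log$ and uniform random draws.

**Theorem 2.** Let $\beta<0$, and let the fields be i.i.d. $\mathcal N(0,H)$ with $H>0$ rational. Suppose that
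$$(\Delta-4)\kappa\ge1,$$
and that $\kappa\le1/7$ or $\Delta\ge1600$. There is $c>0$ such that, unless $\mathsf{NP}=\mathsf{RP}$, no randomized polynomial-time algorithm does either of the following on all large graphs of maximum degree at most $\Delta$:

(a) estimate $\log Z$ within $\pm cn$, with probability at least $3/4$ over the fields and its own coins;

(b) sample within total variation distance $c$ of $\mu$, for a set of fields of probability at least $3/4$.

Here the algorithm reads binary digits of the fields on demand. For each antiferromagnetic model with $\kappa\le1/7$, the two theorems decide all but three values of $\Delta$.

**Corollary 3.** Let the fields be i.i.d. $\mathcal N(0,H)$.

1. If $H\ge\frac2\pi\beta^2(\Delta-1)^2$, then on every graph of maximum degree $\Delta\ge2$ there are, with probability $1-o(1)$, an FPTAS and a polynomial-time sampling scheme.
2. The same holds on $\mathcal G(n,D/n)$, for $D\ge1$, if $H\ge\frac2\pi\beta^2D^2$.
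3. If $\beta<0$ and $\Delta\ge\Delta_0(\beta)$, the conclusion of Theorem 2 holds for every rational $0<H\le\frac2\pi\beta^2(\Delta-5)^2$.

*Proof.* Part 1 follows from (2) and Theorem 1 with $\delta=1/n$.

For part 2, choose $d\in(D,1/\kappa)$. The number $c_r$ of self-avoiding walks with $r$ edges has mean at most $nD^r$. So $A=\sum_rc_rd^{-r}$ has mean $O(n)$.

For part 3, note that $\kappa=b\sqrt{2/(\pi H)}\,(1-O_b(1/H))$, since $\int x^2f'(x)\,dx<\infty$. At $H=\frac2\pi\beta^2(\Delta-5)^2$ this exceeds $1/(\Delta-4)$ for large $\Delta$. Now use monotonicity in $H$. ∎

For Gaussian fields, the linear-time bound (c) covers all of the regime (1). Indeed, (1) forces $b\Delta<\sqrt H$, so its left side is at least $e^{-1/2}\Delta\kappa$, which gives $\Delta(\Delta-1)\kappa<1$.

No hardness is claimed for $\beta>0$. In that case Proposition 7 shows that the numerical hypotheses of Theorem 2 imply spontaneous magnetization on suitable graphs of large girth.

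### Ideas and credit

The recursion we use is Weitz's [4], and measuring a graph by its self-avoiding walks follows [8]. We average its derivative over the fields in an order that makes repeated fields in the tree harmless.

This averaging needs boundary conditions that do not depend on the fields, which rules out the usual spin-by-spin sampler. We instead turn the recursive coupling of [9, 10] into an algorithm. Its coins are evaluated lazily, in the spirit of [11].

The hardness proof follows the general strategy of encoding MAX-CUT in the phases of bipartite gadgets [12, 6, 7]. Our gadgets must be chosen before the fields are seen, so their analysis and the connections between them are different.

## 2. The algorithms

### 2.1 The recursion

A *node* is a triple $\gamma=(U,z,v)$ with $v\in U\subseteq V$ and $z\in\mathbb R^U$. Let $\mu_\gamma$ be the Ising measure on $G[U]$ with fields $h+z$. Define the *effective field* $x_\gamma$ by
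$$\mu_\gamma(\sigma_v=s)=\mathsf p(sx_\gamma),\qquad \mathsf p(x)=\tfrac12(1+\tanh x).$$

Let $u_1,\dots,u_k$ be the neighbours of $v$ in $U$, in a fixed order. The children of $\gamma$ are
$$\gamma_j=\Big(U\setminus\{v\},\ \ z+\beta\sum_{i<j}e_{u_i}-\beta\sum_{i>j}e_{u_i},\ \ u_j\Big),\qquad 1\le j\le k.$$
Let $\nu_{j-1}$ and $\nu_j$ be $\mu_{\gamma_j}$ with an extra field $-\beta$ and $+\beta$, respectively, at $u_j$. These definitions agree for consecutive $j$. The measures $\nu_0$ and $\nu_k$ are $\mu_\gamma$ conditioned on $\sigma_v=-1$ and on $\sigma_v=+1$.

The ratio of the partition functions of $\nu_j$ and $\nu_{j-1}$ is $\exp(2f_\beta(x_{\gamma_j}))$, where $f_\beta=\operatorname{sgn}(\beta)f$. Telescoping gives
$$x_\gamma=h_v+z_v+\sum_{j=1}^kf_\beta(x_{\gamma_j}).\tag{3}$$

Order the vertices $v_1,\dots,v_n$. Let $\rho_i$ be the node at $v_i$ with $U=\{v_1,\dots,v_i\}$ and $z_u=-\beta|N(u)\setminus U|$. Thus $\mu_{\rho_i}$ is $\mu$ conditioned on $v_{i+1},\dots,v_n$ having spin $-1$. Expanding the probability of the all-minus configuration gives
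$$\log Z=\beta|E|-\sum_vh_v+\sum_{i=1}^n\log\big(1+e^{2x_{\rho_i}}\big).\tag{4}$$
The roots $\rho_i$ and their descendants form a forest *that does not depend on $h$*. Its nodes at depth $r$ correspond to distinct self-avoiding walks with $r$ edges.

Define intervals
$$X_0(\gamma)=h_v+z_v+[-kb,kb],\qquad X_r(\gamma)=h_v+z_v+\sum_jf_\beta\big(X_{r-1}(\gamma_j)\big).$$
By (3), they contain $x_\gamma$. Let $\ell_r(\gamma)$ be the length of $X_r(\gamma)$. Let $P_\gamma$ be the product of $f'(x_{\gamma'})$ over the strict ancestors $\gamma'$ of $\gamma$ other than the root. Summing over the whole forest, put
$$S=\sum_\gamma P_\gamma,\qquad S_r=\sum_\gamma P_\gamma\,\ell_r(\gamma).$$

**Lemma 4.** For some $C=C(b,d,\kappa)$, we have $\mathbb ES\le CA$ and $\mathbb ES_r\le CA(d\kappa)^r$.

*Proof.* For $\gamma=(U,z,v)$, both $x_\gamma-h_v$ and $X_r(\gamma)-h_v$ depend only on the fields in $U\setminus\{v\}$. Integrating over $h_v$ alone therefore gives
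$$\mathbb E_{h_v}f'(x_\gamma)\le\kappa,\qquad \mathbb E_{h_v}\operatorname{length}f_\beta(X_r(\gamma))\le\kappa\,\ell_r(\gamma).\tag{5}$$
By induction on $r$, $\mathbb E\ell_r(\gamma)$ is at most $2b\kappa^r$ times the number of descendants $r+1$ levels below $\gamma$.

Let $\gamma^0,\dots,\gamma^j=\gamma$ be the branch from a root to $\gamma$. The field at the vertex of $\gamma^i$ does not occur in any quantity attached to a strict descendant of $\gamma^i$. So we may integrate the fields of $\gamma^1,\dots,\gamma^{j-1}$ in this order, using (5) each time. This gives
$$\mathbb EP_\gamma\le\kappa^{(j-1)_+},\qquad \mathbb E[P_\gamma\ell_r(\gamma)]\le\kappa^{(j-1)_+}\,\mathbb E\ell_r(\gamma).$$
Hence $\mathbb ES\le\sum_j\kappa^{(j-1)_+}Ad^j$ and $\mathbb ES_r\le2b\kappa^r\sum_j\kappa^{(j-1)_+}Ad^{j+r+1}$. Both series converge. ∎

By Markov's inequality and a union bound, with probability at least $1-\delta$,
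$$S\le C'A/\delta,\qquad S_r\le C'A(r+1)^2(d\kappa)^r/\delta\quad\text{for all }r.\tag{6}$$
On this event, $S_r\le\varepsilon/4$ for some $r=O(1+\log(A/(\varepsilon\delta)))$. Computing one interval $X_r(\gamma)$ visits at most $A(r+2)d^{r+1}$ nodes, and $n\le A$.

**Proof of Theorem 1(a).** Substitute the intervals $X_r(\rho_i)$ into (4) for $r=0,1,\dots$, and stop when the resulting interval has length at most $\varepsilon$. At stage $r$ its length is at most $2S_r$. ∎

### 2.2 The sampler

For $\gamma=(U,z,v)$, the procedure $\mathrm{Flip}(\gamma)$ modifies $\sigma_U$ as follows.

1. Put $s=\sigma_v$, and then set $\sigma_v=-s$.
2. Visit the children in increasing order if $s=-1$, and in decreasing order if $s=+1$. At $\gamma_j$, let $\tau$ be the current spin of $u_j$. Toss a coin with success probability $q(x_{\gamma_j})$, where
$$q(x)=\Big(1-\frac{\mathsf p(\tau(x-s\beta))}{\mathsf p(\tau(x+s\beta))}\Big)_+ .$$
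On success, call $\mathrm{Flip}(\gamma_j)$.

**Lemma 5.** Suppose the input has law $\mu_\gamma(\cdot\mid\sigma_v=s)$. Then the output has law $\mu_\gamma(\cdot\mid\sigma_v=-s)$. The child $\gamma_j$ is called with probability $f'(x_{\gamma_j})$. Given that it is called with spin $\tau$, its input has law $\mu_{\gamma_j}(\cdot\mid\sigma_{u_j}=\tau)$.

*Proof.* Induct on $|U|$. Take $s=-1$; the other case is symmetric. We show that step $j$ transforms $\nu_{j-1}$ into $\nu_j$.

Given $\sigma_{u_j}$, both measures have the conditional law $\mu_{\gamma_j}(\cdot\mid\sigma_{u_j})$. The coin depends on the configuration only through $\sigma_{u_j}$, so conditioning on its outcome preserves this law. By induction, the conditional law is again correct after a recursive call, for the new value of $\sigma_{u_j}$.

Finally, the coin moves exactly the excess mass from the spin value whose probability decreases to the other value. That mass is $\mathsf p(x_{\gamma_j}+b)-\mathsf p(x_{\gamma_j}-b)=f'(x_{\gamma_j})$. ∎

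**Proof of Theorem 1(b) and (c).** Start from the all-minus configuration. For $i=1,\dots,n$, toss a coin with success probability $\mathsf p(x_{\rho_i})$, and call $\mathrm{Flip}(\rho_i)$ on success. By Lemma 5 and induction, after step $i$ the first $i$ spins have law $\mu_{\rho_i}$. So the output has law $\mu$. Lemma 5 also shows that the coin at a node $\gamma$ is tossed with probability at most $P_\gamma$. It is never tossed twice.

Each success probability is a monotone $2$-Lipschitz function $q$ of $x_\gamma$. This is clear for the roots. For the other nodes, the ratio $\mathsf p(y-b)/\mathsf p(y+b)$ is at most $1$ and has logarithmic derivative $2f'(y)\in[0,2]$.

To toss a coin, draw a uniform $\xi\in[0,1]$ and compute $X_0(\gamma),X_1(\gamma),\dots$ until $\xi\notin q(X_r(\gamma))$. This decides exactly whether $\xi<q(x_\gamma)$. It terminates almost surely, because $X_n(\gamma)=\{x_\gamma\}$.

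Given $h$, the expected number of coins is at most $S$, and the expected number undecided after stage $r$ is at most $2S_r$. So on the event (6), with probability at least $1-\varepsilon$, there are at most $2S/\varepsilon$ coins and all are decided at logarithmic depth. This proves (b).

For bounded degree, a depth-first traversal maintains $(U,z)$ at constant cost per node. With $d=\Delta-1$, the expected total cost is
$$O\Big(\mathbb ES+\sum_r(r+2)d^{r+1}\,\mathbb ES_r\Big).$$
This is $O(n)$ when $d^2\kappa<1$, proving (c). ∎

**Remark.** We used (5) only at non-root nodes. For these, $X_r(\gamma)-h_v\subseteq[-b(\Delta-1),b(\Delta-1)]$, so the supremum defining $\kappa$ may be restricted to this range of $a$. Then, for every $K\ge b\Delta$,
$$\kappa\le\max_v\mathbb P(|h_v|<K)+\big(1+e^{2(K-b\Delta)}\big)^{-1}.$$
Thus Theorem 1 also covers the non-Gaussian conditions of [1, Remark 2] and [2].

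## 3. An instability estimate

The rest of the paper proves Theorem 2. From now on $g$ denotes an $\mathcal N(0,H)$ variable, with density $\varphi$. Put $W=g+L$ and
$$\kappa(a)=\mathbb Ef'(g+a)=\mathbb P(|a+W|\le b),$$
so that $\kappa=\kappa(0)$. For an integer $d$, define
$$\Lambda_d=d\cdot\inf\ \mathbb E\,\kappa(y+\xi_1+\dots+\xi_d).$$
The infimum is over $|y|\le b$ and independent symmetric random variables $\xi_i\in[-b,b]$.

**Lemma 6.** Under the hypotheses of Theorem 2, $\Lambda_d>1$ for some integer $2\le d\le\Delta-2$.

*Proof.* **Case $\kappa\le1/7$.** The function $\psi(x)=e^{x^2}\operatorname{sech}^2x$ is log-convex and at least $1$. Put $K=2H+1$. Completing the square shows that $W$ has density
$$\phi(x)=\frac{e^{-x^2/K}}{2\sqrt K}\ \mathbb E\,\psi\Big(\frac xK+\frac g{\sqrt K}\Big).$$
The expectation is again log-convex in $x$ and at least $1$. Log-convexity and the AM–GM inequality give
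$$\phi(x+a)+\phi(x-a)\ge2\phi(x)e^{-a^2/K}.$$
Integrating over $|x|\le b$ yields $\kappa(a)\ge\kappa e^{-a^2/K}$. Set $u=b/\sqrt K$. Jensen's inequality and the lower bound on $\phi$ give, respectively,
$$\Lambda_d\ge d\kappa\,e^{-(d+1)u^2},\qquad \kappa\ge\int_0^ue^{-x^2}dx .$$
The second inequality forces $u\le1.01\kappa$, because $\int_0^te^{-x^2}dx\ge t-t^3/3>\kappa$ at $t=1.01\kappa$.

Take $d=\lceil1/\kappa\rceil+2\le\Delta-2$. Then $d\kappa\ge1+2\kappa$ and $(d+1)\kappa\le1+4\kappa$. Hence
$$\log\Lambda_d\ge2\kappa(1-\kappa)-1.03\,\kappa(1+4\kappa)>0 .$$

**Case $\kappa>1/7$.** Here $\Delta\ge1600$. Let $T=W+\xi_1+\dots+\xi_d$. The interval $[-b-y,b-y]$ contains $[0,b]$ or $[-b,0]$. By symmetry,
$$\mathbb P(|y+T|\le b)\ge\tfrac12\mathbb P(|T|\le b).$$

Condition on the absolute values of the $d+1$ summands. With probability $\kappa$ all are at most $b$. In that case $T=\sum a_i\epsilon_i$, with independent uniform signs $\epsilon_i$ and $0\le a_i\le b$. Conditionally,
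$$\mathbb E|T|=\sum_ia_i\,\mathbb E[\epsilon_i\operatorname{sgn}T]\le\sum_ia_i\,\mathbb P(|T-a_i\epsilon_i|\le a_i)\le2\,\mathbb P(|T|\le b)\sum_ia_i .$$
The sharp Khintchine inequality [13] gives $\mathbb E|T|\ge\|a\|_2/\sqrt2\ge\|a\|_1/\sqrt{2(d+1)}$. Therefore
$$\Lambda_d\ge\frac{d\kappa}{4\sqrt{2(d+1)}},$$
which exceeds $1$ at $d=1598$. ∎

## 4. Spontaneous magnetization

Fix $d$ from Lemma 6. Let $B$ run through a sequence of finite, bipartite, arc-transitive $(d+1)$-regular graphs whose girth tends to infinity.

Such graphs exist. The free product of $d+1$ copies of $\mathbb Z_2$ is residually finite, so it has finite-index normal subgroups containing no short nontrivial word. Intersect one with its images under permutations of the generators and with the subgroup of even words. Then take the Cayley graph of the quotient.

Brackets $\langle\cdot\rangle$ denote Gibbs averages. The subscript $h+t$ means that $t$ is added to every field.

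**Proposition 7.** There is $m_0=m_0(b,H,d)>0$ with the following property. Give $B$ coupling $+b$ and fields $h_v=g_v+z_v$. Here the $g_v$ are i.i.d. $\mathcal N(0,H)$, and the $z_v$ are independent of them and i.i.d. with any fixed symmetric law on $[-b,b]$. Then, for every $t>0$ and any vertex $o$,
$$\liminf_B\ \mathbb E\langle\sigma_o\rangle_{h+t}\ge m_0 .$$

*Proof.* Let $u_0,\dots,u_d$ be the neighbours of $o$, and let $B_i$ be $B$ without the edge $ou_i$. Put
$$Y_i=\operatorname{artanh}\big(\theta\langle\sigma_{u_i}\rangle_{B_i}\big),$$
which is $f$ of the effective field at $u_i$ in $B_i$. Write $\partial_v=\partial/\partial h_v$.

For any node $\gamma$, the derivative $\partial_vx_\gamma$ is half the difference of two conditional means of $\sigma_v$. By the FKG inequality it lies in $[0,1]$. In particular,
$$0\le\theta\operatorname{Cov}_{B_i}(\sigma_{u_i},\sigma_v)\le\partial_vY_i\le1.\tag{7}$$

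**Step 1: distant fields have small influence.** The function $s\mapsto\mathbb EY_i(h+s)$ takes values in $[-b,b]$ and does not depend on $i$. Choose $t_B\in[t/2,t]$ at which its derivative is at most $4b/t$. We work with the fields $h+t_B$ from now on. With $a_{iv}=\mathbb E\,\partial_vY_i$, we claim
$$\sum_va_{iv}\le\frac{4b}t,\qquad a_{iv}\le\frac{4b}{t\operatorname{dist}_{B_i}(u_i,v)}.\tag{8}$$
The first bound is the choice of $t_B$.

For the second, expand $Y_i$ by the recursion (3). Let $I_\gamma$ be the product of $f'(x_{\gamma'})$ along the branch from the root to $\gamma$, with both ends included. The chain rule gives $\sum_v\partial_vY_i=\sum_\gamma I_\gamma$. For each $r\le\operatorname{dist}_{B_i}(u_i,v)$, it also gives
$$\partial_vY_i=\sum_{\operatorname{depth}\gamma=r}I_\gamma\,\partial_vx_\gamma\le\sum_{\operatorname{depth}\gamma=r}I_\gamma .$$
Sum over these $r$ and take expectations.

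**Step 2: the tree recursion holds approximately.** By (3), the effective field at $o$ has the form $h_o+t_B+\sum_if(\tilde x_i)$. The sum is over $0\le i\le d$ in $B$, and over $1\le i\le d$ in $B_0$. In both cases the $\tilde x_i$ are independent of $h_o$.

The measure defining $\tilde x_i$ is obtained from the Gibbs measure on $B_i$ by removing the other edges at $o$ and adding offsets at the other $u_l$. This is a reweighting by $e^\Phi$, where $|\Phi|\le2db$ and $\Phi$ depends only on the spins in
$$D_i=\{o\}\cup\{u_l:l\ne i\}.$$
For a constant $C$, both functions $C\sum_{v\in D_i}\sigma_v\pm e^\Phi$ are increasing. So FKG gives
$$|\operatorname{Cov}_{B_i}(\sigma_{u_i},e^\Phi)|\le C\sum_{v\in D_i}\operatorname{Cov}_{B_i}(\sigma_{u_i},\sigma_v).$$
The distance from $u_i$ to $D_i$ in $B_i$ tends to infinity. By (7) and (8),
$$\mathbb E|f(\tilde x_i)-Y_i|\to0.$$

**Step 3: the $Y_i$ are asymptotically independent.** Let $T$ be the increasing map with $T(g)\overset{d}{=}g+z$. It is odd and smooth, and $|T(x)-x|\le b$. We first check that it is Lipschitz.

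Let $\eta(x)=\varphi(x)/\mathbb P(g>x)$ be the Gaussian hazard rate, which is increasing. The hazard rate of $g+z$ at $y$ is a weighted average of $\eta(y-z)$, so it is at least $\eta(y-b)$. Differentiating $\log\mathbb P(g>x)=\log\mathbb P(g+z>T(x))$ gives $T'(x)\le\eta(x)/\eta(x-2b)$. This is bounded for $x\ge0$, and $T'$ is even.

Write $h_v=T(\xi_v)$ with $\xi_v$ i.i.d. $\mathcal N(0,H)$, and let $\xi^\rho$ be a $\rho$-correlated copy of $\xi$. As in the semigroup proof of Talagrand's $L^1$–$L^2$ inequality [14], we use the Gaussian covariance identity and hypercontractivity:
$$\operatorname{Cov}(F_1,F_2)=H\int_0^1\mathbb E\big[\nabla F_1(\xi)\cdot\nabla F_2(\xi^\rho)\big]d\rho,\qquad \mathbb E[F_1(\xi)F_2(\xi^\rho)]\le\|F_1\|_{1+\rho}\|F_2\|_{1+\rho}.$$

Fix $i\ne l$ and put $\delta_B=\max_va_{iv}a_{lv}$. Since the girth diverges, every $v$ is far from $u_i$ in $B_i$ or far from $u_l$ in $B_l$. So $\delta_B\to0$ by (7) and (8). The same two bounds, with Cauchy–Schwarz, give
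$$\operatorname{Cov}(Y_i,Y_l)\le C\int_0^1\sum_v(a_{iv}a_{lv})^{1/(1+\rho)}d\rho\le\frac{4bC}t\int_0^1\delta_B^{(1-\rho)/4}d\rho\to0 .$$

The $Y_i$ are increasing functions of independent variables. Newman's inequality [15] therefore applies:
$$\Big|\mathbb Ee^{\mathrm i\sum_lr_lY_l}-\prod_l\mathbb Ee^{\mathrm ir_lY_l}\Big|\le\sum_{i\ne l}|r_ir_l|\operatorname{Cov}(Y_i,Y_l).$$
Hence every joint limit law of the $Y_i$ is a product measure.

**Step 4: the limit is biased.** Pass to a subsequence that attains the liminf, along which $t_B\to t_*>0$ and the law of $Y_0$ converges to some $\nu$. Let $Y_0^+,\dots,Y_d^+$ be i.i.d. with law $\nu$ and independent of $h_o$. Steps 2 and 3, together with arc-transitivity, give
$$Y_0^+\overset d=f\Big(h_o+t_*+\sum_{i=1}^dY_i^+\Big),\qquad \mathbb E\langle\sigma_o\rangle_{h+t_B}\to\mathbb E\tanh\Big(h_o+t_*+\sum_{i=0}^dY_i^+\Big).\tag{9}$$

Since $Y_0(h+t_B)\ge Y_0(h-t_B)\overset d=-Y_0(h+t_B)$, the law $\nu$ stochastically dominates its reflection. The quantile coupling gives independent pairs $Y_i^-\le Y_i^+$ with $Y_i^-\overset d=-Y_i^+$ and with symmetrically distributed midpoints. Put $\bar y=\mathbb EY_0^+\ge0$. Each $Y_i^\pm$ is at $L^1$ distance $\bar y$ from its midpoint.

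The function $F(a)=\mathbb Ef(h_o+a)$ is odd and strictly increasing. Its derivative $F'(a)=\mathbb E\kappa(z_o+a)$ is $1$-Lipschitz. By (9) and $t_*>0$,
$$\begin{aligned}2\bar y&>\mathbb EF\Big(\sum_{i=1}^dY_i^+\Big)-\mathbb EF\Big(\sum_{i=1}^dY_i^-\Big)\\&=\sum_{i=1}^d\mathbb E\int_{Y_i^-}^{Y_i^+}F'\Big(y+\sum_{1\le l<i}Y_l^++\sum_{l>i}Y_l^-\Big)dy\ \ge\ 2\bar y\,(\Lambda_d-d^2\bar y).\end{aligned}$$
In the last step we replaced the other $d-1$ variables by their midpoints. Together with $z_o$, these are $d$ independent symmetric variables in $[-b,b]$. It follows that $\bar y>0$, and then that $\bar y>(\Lambda_d-1)/d^2$.

Finally, by symmetry the limit in (9) is at least
$$\tfrac12\mathbb E\Big[\tanh\Big(h_o+\sum_iY_i^+\Big)-\tanh\Big(h_o+\sum_iY_i^-\Big)\Big]\ge\bar y\min_{|a|\le(d+2)b}\mathbb E\operatorname{sech}^2(g+a).$$
This lower bound is independent of $t$ and of the law of $z$. Since $\langle\sigma_o\rangle_{h+t}\ge\langle\sigma_o\rangle_{h+t_B}$, the proof is complete. ∎

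## 5. Long paths as weak couplings

Consider a path $v,1,2,\dots,3R,u$ with coupling $+b$ and i.i.d. $\mathcal N(0,H)$ fields $g_1,\dots,g_{3R}$ at the interior vertices. Let $z$ be the field that the path induces at $u$ when $v$ is deleted. Define $z'$ at $v$ in the same way. Summing out the interior spins gives a weight
$$\exp\big(c+(z+\zeta)\sigma_u+(z'+\zeta')\sigma_v+J\sigma_u\sigma_v\big),$$
which defines the random variables $c,\zeta,\zeta',J$.

Let $\mathbf g=(g_{3R},\dots,g_{2R+1})$ and $\mathbf g'=(g_1,\dots,g_R)$ be the fields nearest to $u$ and to $v$. Put
$$\bar J=\mathbb EJ,\qquad w(\mathbf g)=\mathbb E[J\mid\mathbf g]/\bar J,\qquad \tilde w(\mathbf g')=\mathbb E[\zeta\mid\mathbf g']/\bar J.$$

**Lemma 8.** We have $0<J\le b\theta^{3R}$ and $|\zeta|,|\zeta'|\le J$. For each $R$, the function $w$ is bounded, nonnegative and even, with mean $1$. The function $\tilde w$ is odd, and $|\tilde w|\le w$. As $R\to\infty$, each of the following has $L^1$ norm $o(\bar J)$:
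$$\begin{gathered}\mathbb E[J\mid\mathbf g,\mathbf g']-\bar Jw(\mathbf g)w(\mathbf g'),\\ \mathbb E[\zeta\mid\mathbf g,\mathbf g']-\bar Jw(\mathbf g)\tilde w(\mathbf g'),\qquad \mathbb E[\zeta'\mid\mathbf g,\mathbf g']-\bar J\tilde w(\mathbf g)w(\mathbf g').\end{gathered}$$

*Proof.* For $y_0\in[-b,b]$, put $x_i=g_i+y_{i-1}$ and $y_i=f(x_i)$. As a function of $y_0$, the value $y_{3R}$ equals $z$ at $0$ and $z+\zeta\pm J$ at $\pm b$. Its derivative is $\Pi=\prod_if'(x_i)\in(0,\theta^{3R}]$. Hence
$$J=\frac12\int_{-b}^b\Pi\,dy_0,\qquad \zeta=\frac12\int_{-b}^b\operatorname{sgn}(y_0)\,\Pi\,dy_0 .\tag{10}$$
The bounds and parities follow from (10), path reversal and spin-flip symmetry.

Let $Q$ be the probability measure on $(y_0,g_1,\dots,g_{3R})$ with density $\Pi/(2\bar J)$ with respect to $dy_0$ times the Gaussian law. By (10), the first two limits follow if, under $Q$, the joint law of $(y_0,\mathbf g')$ and $\mathbf g$ is within $o(1)$ in total variation of the product of its two marginals. The third limit then follows by path reversal.

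Define $\psi_{3R}=1$ and
$$\psi_{i-1}(y)=\int\varphi(x-y)f'(x)\psi_i(f(x))\,dx.$$
Under $Q$, the conditional density of $x_i$ given the past is proportional to $\varphi(x-y_{i-1})f'(x)\psi_i(f(x))$.

By backward induction, each $\psi_i$ is even and unimodal. Also $\varphi(x-y)+\varphi(x+y)\ge2e^{-y^2/(2H)}\varphi(x)$. Consequently,
$$e^{-b^2/(2H)}\psi_i(0)\le\psi_i(y)\le\psi_i(0)\qquad(|y|\le b).$$
So the transition density of the Markov chain $(x_i)$ is at least $e^{-b^2/(2H)}\varphi(x-y_{i-1})f'(x)$. On $[0,1]$ this is at least some $c_0(b,H)>0$.

Two copies of the chain with arbitrary pasts up to time $R$ can thus be coupled to agree from time $2R$ on, except with probability $(1-c_0)^R$. Since $\mathbf g$ is a function of $x_{2R},\dots,x_{3R}$, this proves the required independence. ∎

## 6. The reduction

Let $\Gamma$ be a cubic graph on $N$ vertices. Put
$$\mathrm{OPT}=\max_{s\in\{\pm1\}^N}\Big(-\sum_{xy\in E(\Gamma)}s_xs_y\Big)=2\,\mathrm{maxcut}(\Gamma)-\tfrac32N\ \ge0 .$$
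For some absolute $\delta_0>0$, it is NP-hard to approximate OPT within $\delta_0N$ [16].

### 6.1 Construction

The parameters are an even integer $R$, a rational $\varepsilon>0$, and a graph $B$ from Section 4. They will be chosen in this order, independently of $\Gamma$. In this section, $n$ denotes the size of each side of $B$. Call the vertices of one side *terminals*.

Build a random graph $G$ as follows.

1. Take a copy $B_x$ of $B$ for each vertex $x$ of $\Gamma$. Attach a pendant path of $R$ vertices, called a *stub*, to every vertex of every copy.
2. For each edge $xy$ of $\Gamma$ and each pair of terminals $u\in B_x$, $v\in B_y$, make an independent Poisson$(\varepsilon/n)$ number of *proposals* $uv$.
3. If no other proposal involves $u$ or $v$, accept the proposal $uv$: join the free ends of the two stubs through a path of $R$ new vertices. Call the resulting path a *link*.
4. Extend every unused stub by $2R$ new vertices.

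The graph $G$ has $O(N)$ vertices and maximum degree $d+2\le\Delta$. Give it coupling $-b$ and i.i.d. $\mathcal N(0,H)$ fields.

Reversing the spin and the field at a set of vertices preserves both $Z$ and the law of the fields. Do this at the non-terminal side of each $B_x$ and at alternate vertices along the paths. Since $R$ is even, we can make every coupling $+b$ except one in each link $uv$. The exception is the edge joining the middle section to the stub of $v$, which stays at $-b$.

Let $\mathbf g_u$ be the fields on the stub of $u$, and write $w_u=w(\mathbf g_u)$ and $\tilde w_u=\tilde w(\mathbf g_u)$. Now sum out all path spins. A pendant path adds a field $z_u$ at its base $u$. For a link, apply Section 5 after reversing $v$ and its stub. The link adds fields $z_u=z$ and $z_v=-z'$, together with an interaction
$$\Phi_{uv}=\zeta\sigma_u-\zeta'\sigma_v-J\sigma_u\sigma_v,\qquad |\Phi_{uv}|\le3J .$$
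By Lemma 8,
$$\mathbb E[\Phi_{uv}\mid\mathbf g_u,\mathbf g_v]=-\bar J\big(w_uw_v\sigma_u\sigma_v+w_u\tilde w_v\sigma_u+\tilde w_uw_v\sigma_v\big)+\text{error},\tag{11}$$
where the maximum of the absolute error over the spins has expectation $o_R(1)\bar J$.

Distinct vertices of one copy $B_x$ use disjoint paths. So *within each copy*, the triples $(g_u,\mathbf g_u,z_u)$ are i.i.d., where $g_u$ is the field at $u$ itself. Their law is symmetric and is the same for linked and unlinked vertices. Also $|z_u|\le b$. Different copies may be dependent, but we never use independence between them.

Define
$$\mathcal H_x=b\sum_{uv\in E(B_x)}\sigma_u\sigma_v+\sum_{u\in B_x}(g_u+z_u)\sigma_u,\qquad M_x=\frac1n\sum_{\text{terminals }u\in B_x}w_u\sigma_u .$$
Put $\alpha=\varepsilon\bar J$. For $\tau\in[0,1]$, let
$$Z_\tau=\sum_\sigma\exp\Big(\sum_x\mathcal H_x+\tau\sum_{\text{links}}\Phi_{uv}-(1-\tau)\,\alpha n\sum_{xy\in E(\Gamma)}M_xM_y\Big).$$
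Expectations below are over both the graph and the fields. Since $\Gamma$ is cubic, the expected numbers of links and of pendant paths are fixed multiples of $N$. Hence
$$\mathbb E\log Z_G=c_1N+\mathbb E\log Z_1,\tag{12}$$
where $c_1$ does not depend on $\Gamma$.

### 6.2 Replacing the links by a mean-field interaction

**Lemma 9.** Uniformly in $\Gamma$,
$$|\mathbb E\log Z_1-\mathbb E\log Z_0|\le\alpha nN\big(o_R(1)+O(\varepsilon)+O_R(n^{-1/2})\big).$$
The term $o_R(1)$ tends to zero as $R\to\infty$, uniformly in $\varepsilon$ and $B$.

*Proof.* We have
$$\frac d{d\tau}\mathbb E\log Z_\tau=\mathbb E\sum_{\text{links}}\langle\Phi_{uv}\rangle_\tau+\alpha n\sum_{xy\in E(\Gamma)}\mathbb E\langle M_xM_y\rangle_\tau.\tag{13}$$
A Poisson$(\lambda)$ variable $X$ satisfies $\mathbb E[XF(X)]=\lambda\mathbb EF(X+1)$. So a terminal pair $u,v$ contributes
$$\frac\varepsilon n\,\mathbb E\big[\mathbf 1_{\mathcal E}\langle\Phi_{uv}\rangle_\tau^+\big]$$
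to the first sum. Here $\mathcal E$ is the event that no proposal involves $u$ or $v$. The superscript $+$ denotes the system in which the two stub extensions are replaced by a link, with the same stubs and fresh middle fields.

This replacement changes $z_u$ and $z_v$ by at most $2b\theta^R$ each, and it adds $\tau\Phi_{uv}$. It does not change the functions $M_x$. Thus the Gibbs measure changes by $O(\theta^R)$ in total variation, and
$$\langle\Phi_{uv}\rangle_\tau^+=\langle\Phi_{uv}\rangle_\tau+O(\theta^R)J.$$

The measure $\langle\cdot\rangle_\tau$ does not depend on the fresh fields. We may therefore integrate them out using (11), with total error $o_R(1)\bar J$. The main term of (11) is at most $3\bar Jw_uw_v$ in absolute value. The event $\mathcal E$ is independent of the stub fields and has probability at least $1-6\varepsilon$. So dropping $\mathbf 1_{\mathcal E}$ costs $O(\varepsilon\bar J)$.

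Now sum over the $n^2$ terminal pairs belonging to an edge $xy$. The main terms give
$$-\alpha n\,\mathbb E\big[\langle M_xM_y\rangle_\tau+\langle M_x\rangle_\tau\tilde M_y+\tilde M_x\langle M_y\rangle_\tau\big],$$
where $\tilde M_x$ is the average of $\tilde w_u$ over the terminals of $B_x$. The $\tilde w_u$ are bounded, centred and i.i.d., so $\mathbb E|\tilde M_x|=O_R(n^{-1/2})$. The remaining term cancels the second sum in (13). Integrate over $\tau$. ∎

### 6.3 Evaluating the mean-field model

Fix $R$, and put $\omega=\sup w$. For a single copy of $B$ with its own Gibbs measure, let
$$p_B(t)=\frac1n\log\langle e^{tnM}\rangle .$$
This function is convex and $\omega$-Lipschitz. Resampling one triple $(g_u,\mathbf g_u,z_u)$ changes $np_B(t)$ by at most $2|g_u-g_u'|+4b+|t|\omega$. So $\operatorname{Var}p_B(t)=O(1/n)$ by the Efron–Stein inequality.

By Arzelà–Ascoli, we may pass to a subsequence of the graphs $B$ along which $p_B(t)\to p(t)$ in $L^2$ for every $t$. The limit $p$ is deterministic, even and convex, with $p(0)=0$. Put $m=p'(0+)\le\omega$.

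**Lemma 10.** For every $R$, we have $m\ge e^{-4b}m_0$.

*Proof.* Write $h=g+z$, and let $s,t>0$. The measure with fields $h+s$ has relative entropy at most $4sn$ with respect to the measure with fields $h$. For a terminal $u$, the Gibbs variational principle and sign symmetry give
$$\mathbb Ep_B(t)\ge t\,\mathbb E[w_u\langle\sigma_u\rangle_{h+s}]-4s=\tfrac t2\,\mathbb E[w_uD]-4s,$$
where $D=\langle\sigma_u\rangle_{h+s}-\langle\sigma_u\rangle_{h-s}$.

We can write $D=\tanh(z_u+a^+)-\tanh(z_u+a^-)$, where $a^+\ge a^-$ are independent of $(\mathbf g_u,z_u)$. Since $\log\operatorname{sech}^2$ is $2$-Lipschitz, replacing $z_u$ by an independent copy changes $D$ by a factor of at most $e^{4b}$. As $\mathbb Ew_u=1$,
$$\mathbb E[w_uD]\ge e^{-4b}\,\mathbb ED=2e^{-4b}\,\mathbb E\langle\sigma_u\rangle_{h+s}.$$
Proposition 7 now gives $p(t)\ge te^{-4b}m_0-4s$. Let $s\downarrow0$. ∎

**Lemma 11.** For every $\delta>0$, the parameters can be chosen so that, for all cubic $\Gamma$,
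$$\big|\mathbb E\log Z_G-c_*N-\alpha nm^2\,\mathrm{OPT}\big|\le\delta\,\alpha nm^2N .$$
The constant $c_*$ does not depend on $\Gamma$.

*Proof.* Write $\mathbb E\log Z_0=c_2N+\mathcal F$, where $c_2$ is the expected log partition function of one copy and
$$\mathcal F=\mathbb E\log\Big\langle\exp\Big(-\alpha n\sum_{xy\in E(\Gamma)}M_xM_y\Big)\Big\rangle .$$
The bracket is taken under the product of the Gibbs measures of the copies.

*Upper bound.* Truncate each $M_x$ to $[-m,m]$. A multilinear function on a cube attains its maximum at a corner. Therefore
$$-\sum_{xy}M_xM_y\le m^2\,\mathrm{OPT}+3\omega\sum_x(|M_x|-m)_+ .$$
With $t=3\omega\alpha$, we have $e^{tn(|M|-m)_+}\le1+e^{tn(M-m)}+e^{tn(-M-m)}$. Since $p(\pm t)\ge mt$, it follows that
$$\mathcal F\le\alpha nm^2\,\mathrm{OPT}+nN\big(p(t)-mt+o_B(1)\big).\tag{14}$$
For fixed $R$, the definition of $m$ gives $p(t)-mt=o(\alpha)$ as $\varepsilon\to0$.

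*Lower bound.* Let $(s_x)$ attain OPT, and let $t'>0$ be a point where $p$ is differentiable. Tilt the measure on $B_x$ by $e^{s_xt'nM_x}$. Each tilt has relative entropy at most $2t'\omega n$.

The tilted mean of $M_x$ is $p_{B_x}'(s_xt')$. It is bounded, and by convexity it converges in probability to $s_xp'(t')$. Since $p'(t')\ge m$ and $\mathrm{OPT}\ge0$, the variational principle gives
$$\mathcal F\ge\alpha nm^2\,\mathrm{OPT}-nN\big(2t'\omega+o_B(1)\big).\tag{15}$$
The errors $o_B(1)$ in (14) and (15) are controlled by the law of a single copy, so they are uniform in $\Gamma$.

*Choice of parameters.* Combine (12), Lemma 9, (14) and (15). First choose $R$ so that the term $o_R(1)$ is small compared with $\delta e^{-8b}m_0^2$. By Lemma 10, it is then small compared with $\delta m^2$. Next choose $\varepsilon$ small, then $t'$ small, and finally $B$ far along the subsequence. ∎

### 6.4 Proof of Theorem 2

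Apply Lemma 11 with $\delta=\delta_0/4$. The parameters are now constants. They, and rational approximations to $c_*$ and $\alpha nm^2$, can be built into the reduction. The Poisson variables and the requested digits of the Gaussians can be generated in polynomial time with negligible total variation error.

It suffices to estimate $\mathbb E\log Z_G$ within $\delta'N$, for a small constant $\delta'>0$, with probability at least $2/3$. This approximates OPT within $\delta_0N$. It follows that $\mathsf{NP}\subseteq\mathsf{BPP}$, and hence $\mathsf{NP}=\mathsf{RP}$.

**(a)** We have $\mathbb E(\log Z_G)^2=O(N^2)$. Take a large constant number of independent copies of $(G,h)$. By Chebyshev's inequality, the average of their values of $\log Z$ is within $\delta'N/2$ of its mean with probability at least $0.99$. Run the assumed algorithm once on their disjoint union. If $c$ is small enough, this estimates the average within $\delta'N/2$ with probability at least $3/4$.

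**(b)** List the edges of $G$ as $u_1v_1,u_2v_2,\dots$. Let $G_i$ be the spanning subgraph containing the first $i$ edges. Then
$$\mathbb E\log Z_G=\mathbb E\Big[\,|V(G)|\;\mathbb E\log(2\cosh g)+\sum_i\log\big\langle e^{\beta\sigma_{u_i}\sigma_{v_i}}\big\rangle_{G_{i-1}}\Big].$$
The expectation is unchanged if each $G_{i-1}$ receives its own independent fields. The expression in square brackets is always $O(N)$. So the average of constantly many independent copies of it is within $\delta'N/2$ of its mean with probability at least $0.99$.

Form the disjoint union of all the graphs $G_{i-1}$ in all these copies. It has polynomial size, maximum degree at most $\Delta$, and i.i.d. fields. With probability at least $3/4$, the assumed sampler is $c$-accurate on it.

Each observable $e^{\beta\sigma_{u_i}\sigma_{v_i}}$ lies in $[e^{-b},e^b]$. By Hoeffding's inequality, $O(\log N)$ runs of the sampler then estimate every logarithm within $O_b(c)$, with probability at least $0.99$. For small enough $c$, the total error is at most $\delta'N$. ∎
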